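\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\usepackage[a4paper,hmargin=3cm]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fw}{\mathfrak w}
\newcommand{\one}{\mathbf 1}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}

\begin{document}

\title[Multiple recurrence along Friedlander--Iwaniec primes]{Polynomial multiple recurrence along shifted Friedlander--Iwaniec primes}
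\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the parameter in the multidimensional polynomial Szemer\'edi theorem, also in its closest integer form, can be taken to be $p-1$ with $p$ a prime of the form $a^2+b^4$. We also prove mean convergence of polynomial multiple ergodic averages along these primes, whose number up to $x$ is only of order $x^{3/4}/\log x$. Both results follow from our main theorem: after the $W$-trick, the von Mangoldt function of $a^2+b^4$ is Gowers uniform of every order as a function of $(a,b)$.
\end{abstract}

\maketitle

\section{Introduction and main results}

The \emph{upper Banach density} $d^*(E)$ of $E\subseteq\Z^\ell$ is the upper limit of $|E\cap I|/|I|$ over boxes $I$ whose sides tend to infinity. By the polynomial Szemer\'edi theorem of Bergelson and Leibman \cite{BL}, if $d^*(E)>0$ and $\vec q_1,\dots,\vec q_m\colon\Z\to\Z^\ell$ are polynomials vanishing at $0$, then for some $n\ge1$
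$$d^*\big(E\cap(E+\vec q_1(n))\cap\dots\cap(E+\vec q_m(n))\big)>0.$$

Frantzikinakis, Host and Kra \cite{FHK} proved that one may take $n=p-1$ with $p$ prime, after special cases in \cite{Sa,FHK2,WZ,BLZ}. Koutsogiannis \cite{K} extended this to closest integers $[[\vec q_j(n)]]$ of real polynomials, where $[[t]]=[t+1/2]$ is applied to each coordinate. The arithmetic input to these theorems is the Gowers uniformity of the von Mangoldt function, due to Green, Tao and Ziegler \cite{GT1,GT3,GTZ}. Higher order methods have since reached several subsets of the primes: almost twin primes \cite{BST}, Piatetski-Shapiro primes \cite{SS}, and primes with sum-of-digits or nil-Bohr restrictions \cite{Me,Mo}.

We consider the set
$$\F=\{p\text{ prime}:\ p=a^2+b^4\text{ for some integers }a,b\ge1\}.$$
Friedlander and Iwaniec \cite{FI} proved that $|\F\cap[1,x]|\sim cx^{3/4}/\log x$ with $c>0$. To our knowledge, Szemer\'edi's theorem with common difference in $\F-1$ was not previously known. We prove the following.

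\begin{theorem}\label{T:comb}
Let $\vec q_1,\dots,\vec q_m\colon\Z\to\R^\ell$ be polynomials vanishing at $0$, and let $E\subseteq\Z^\ell$ with $d^*(E)>0$. Then the primes $p\in\F$ such that
$$d^*\big(E\cap(E+[[\vec q_1(p-1)]])\cap\dots\cap(E+[[\vec q_m(p-1)]])\big)>0$$
have positive lower relative density in $\F$.
\end{theorem}

A \emph{system} $(X,\mathcal X,\mu,T_1,\dots,T_\ell)$ is a probability space with commuting invertible measure preserving maps. The Furstenberg correspondence principle \cite{Fu} reduces Theorem~\ref{T:comb} to its ergodic form.

\begin{theorem}\label{T:rec}
Let $q_{i,j}\in\R[t]$ with $q_{i,j}(0)=0$ for $1\le i\le\ell$, $1\le j\le m$. For every system and every $A\in\mathcal X$ with $\mu(A)>0$,
$$\liminf_{x\to\infty}\E_{p\in\F\cap[1,x]}\ \mu\Big(A\cap\bigcap_{j=1}^m\Big(\prod_{i=1}^\ell T_i^{-[[q_{i,j}(p-1)]]}\Big)A\Big)>0.$$
\end{theorem}

We also obtain convergence.

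\begin{theorem}\label{T:conv}
For every system, all $q_{i,j}\in\R[t]$ and all $f_1,\dots,f_m\in L^\infty(\mu)$, the averages
$$\E_{p\in\F\cap[1,x]}\prod_{j=1}^m\Big(\prod_{i=1}^\ell T_i^{[q_{i,j}(p)]}\Big)f_j$$
converge in $L^2(\mu)$ as $x\to\infty$.
\end{theorem}

The set $\F$ is too thin to be Gowers uniform in $\Z$: degenerate cubes alone make the $U^5$ norm of its normalized indicator unbounded. We prove instead that uniformity holds in the variables $(a,b)$.

Put $\Psi(a,b)=a^2+b^4$ and $\varphi_*(q)=|(\Z[i]/q)^\times|$. Let $\Lambda'(n)=\log n$ if $n$ is prime, and $\Lambda'(n)=0$ otherwise. For $w>2$ let $W=\prod_{p<w}p$. Call $r\in\{0,\dots,W-1\}^2$ \emph{admissible} if $(\Psi(r),W)=1$, and set
$$\Lambda_{w,r}(n)=\frac\pi4\,\frac{\varphi_*(W)}{W^2}\,\Lambda'\big(\Psi(Wn+r)\big),\qquad n\in\Z^2.$$
Let $\cB=(0,B^2]\times(0,B]$, and for $\Omega\subseteq\cB$ write $\Omega_{w,r}=\{n\in\Z^2:Wn+r\in\Omega\}$. Gowers norms are recalled in Section~\ref{S:tools}.

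\begin{theorem}\label{T:unif}
For every $s\ge1$,
$$\lim_{w\to\infty}\limsup_{B\to\infty}\ \sup_{r,\Omega}\norm{(\Lambda_{w,r}-1)\one_{\Omega_{w,r}}}_{U^s(\cB_{w,r})}=0,$$
where $r$ is admissible and $\Omega\subseteq\cB$ is convex.
\end{theorem}

\begin{remarks*}
i) The shift $p+1$ is not allowed, since no element of $\F+1$ is divisible by $4$.

ii) Theorem~\ref{T:unif} concerns linear patterns in $(a,b)$. It does not produce three-term progressions inside $\F$, a problem recorded in \cite[Problem 3.4]{Co}.
\end{remarks*}

By the inverse theorem, the task is to sum a nilsequence in $(a,b)$ over the Gaussian primes $a+ib^2$. As in \cite{GT3}, we split the nilsequence into a locally constant part and an equidistributed part. We detect primes by Harman's method \cite{Ha}. The locally constant part is treated along the lines of \cite{FI} (see also \cite{HL}), and we quote the character sum estimates of that paper.

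The new difficulty is the equidistributed part. In the bilinear sums, the Cauchy--Schwarz inequality leaves only short parabolic arcs along which to equidistribute. The directions of these arcs form a sparse set, so the usual Vinogradov-type lemmas do not apply. Lemma~\ref{L:dioph} extracts the Diophantine information from this sparse set by differencing and the geometry of numbers.

\medskip
\noindent\textbf{Notation.} We write $e(t)=e^{2\pi it}$, $\norm t$ for the distance from $t$ to $\Z$, $\tau$ for the divisor function, and $\E$ for an average over a finite set. In Sections \ref{S:tools}--\ref{S:unif}, $\mu$ is the M\"obius function. From now on $B$ is large, and
$$x=B^4,\qquad L=\log B,\qquad y=\exp(\sqrt L).$$
A quantity tending to $0$ as $B\to\infty$ and then $w\to\infty$ is written $o_{B;w}(1)$. Implied constants need not be effective.

\section{Definitions and tools}\label{S:tools}

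\subsection{Gaussian integers}
An element or ideal of $\Z[i]$ is \emph{primitive} if no rational prime divides it. Primitive ideals $\fw$ of norm $\Nm\fw=m$ correspond to the roots of $\rho^2\equiv-1\pmod m$, through
$$\fw\mid u+iv\iff u\equiv\rho v\pmod m.$$
For a squarefree ideal $\fe$, the pairs $(a,b)$ with $\fe\mid a+ib^2$ have density $1/\Nm\fe$, as one checks prime by prime. In particular there are $\varphi_*(W)$ admissible classes.

An element or ideal is \emph{$Y$-rough} if it has no prime factor of norm at most $Y$. We write $S_Y$ for the indicator of this property. An element $z=r+is$ is \emph{primary} if $z\equiv1\pmod{2+2i}$, and its \emph{spin} is then the Jacobi symbol $\sigma(z)=\big(\frac s{|r|}\big)$. Every ideal of odd norm has exactly one primary generator.

Parts (i) and (ii) below are \cite[Lemma 3.2 and Proposition 14.1]{FI}. Part (iii) follows from \cite[Theorem $2^\psi$ and Proposition 23.1]{FI}, where the symbol used differs from $\sigma$ by a function of $z$ modulo $8$.

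\begin{theorem}[\cite{FI}]\label{T:FI}
\textup{(i)} For all complex $\alpha_n$,
$$\sum_{D<m\le2D}\ \sum_{\rho^2\equiv-1\,(m)}\Big|\sum_{n\le N}\alpha_ne(\rho n/m)\Big|^2\ll(D+N)\sum_n|\alpha_n|^2.$$
\textup{(ii)} If $\alpha_{rs}$ is supported on $R<r\le2R$, $S<s\le2S$, $(r,2s)=1$, then
$$\sum_{\substack{D<d\le2D\\ d\text{ odd}}}\ \sum_{a\,(d)}\Big|\sum_{s\equiv ar\,(d)}\alpha_{rs}\Big(\frac rd\Big)\Big|^2\le\mathcal N\sum_{r,s}\tau(r)|\alpha_{rs}|^2,$$
where $\mathcal N\ll_\varepsilon D+D^{-1/2}RS+D^{1/3}(RS)^{2/3+\varepsilon}+(R+S)^{1/12}(RS)^{11/12+\varepsilon}$.

\noindent\textup{(iii)} Let $\psi(z)=\chi(z)(z/|z|)^k$ with $\chi$ a character of $(\Z[i]/4d)^\times$, and put $\mathfrak f=d(|k|+1)$. Let $\lambda(n)$ be the sum of $\psi(z)\sigma(z)$ over primary $z$ of norm $n$. Then, for $|\alpha_m|,|\beta_n|\le1$,
$$\sum_{p\le N}\lambda(p)\ll\mathfrak f^{O(1)}N^{76/77},\qquad
\sum_{m\le M,\,n\le N}\alpha_m\beta_n\lambda(mn)\ll_\varepsilon\mathfrak f^{O(1)}(M+N)^{\frac1{12}}(MN)^{\frac{11}{12}+\varepsilon}.$$
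\end{theorem}

We also use the Siegel--Walfisz theorem for $\Z[i]$ (\cite{Mi}, \cite[\S16]{FI}). If $\psi$ is non-trivial on primary elements and $\mathfrak f\le(\log N)^A$, then the sum of $\psi$ over primary primes of norm at most $N$ is $O_A(N(\log N)^{-A})$. With the prime ideal theorem, this gives the expected count of Gaussian primes in polar boxes of relative size $(\log N)^{-A}$ and reduced classes to moduli up to $(\log N)^A$.

Let $z_j=r_j+is_j$ $(j=1,2)$ be primitive, with $\Delta=r_1s_2-r_2s_1\ne0$. Completing $z_1$ to a basis of $\Z[i]$, we see that
\begin{equation}\label{E:t}
z_2\equiv tz_1\pmod\Delta
\end{equation}
for a unique $t\in(\Z/\Delta)^\times$. The next lemma is a form of \cite[Lemma 17.1]{FI}.

\begin{lemma}\label{L:spin}
If $z_1,z_2$ are also primary, $r_1r_2>0$ and $r_1\equiv r_2\pmod8$, then the Jacobi symbol of $t$ modulo the odd part of $|\Delta|$ is $\sigma(z_1)\sigma(z_2)$.
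\end{lemma}

\begin{proof}
For odd $p$ we have, in terms of Hilbert symbols,
$$\Big(\frac tp\Big)^{v_p(\Delta)}\Big(\frac{s_1}p\Big)^{v_p(r_1)}\Big(\frac{s_2}p\Big)^{v_p(r_2)}=(r_1r_2,\Delta)_p\,(r_1,-r_2)_p.$$
This is immediate unless $p$ divides both $r_1$ and $r_2$. In that case $t\equiv s_2/s_1\pmod p$, and the identity follows by expanding $(r_1s_2/\Delta,\,-r_2s_1/\Delta)_p=1$. The right side equals $1$ at $2$ and at $\infty$, where $r_1r_2$ is a square. Now apply the product formula.
\end{proof}

\subsection{Gowers norms and nilsequences}
For a real function $F$ supported on a box $I\subset\Z^k$, put
$$\norm F_{U^s(I)}^{2^s}=|I|^{-s-1}\sum_{n,h_1,\dots,h_s\in\Z^k}\ \prod_{\omega\in\{0,1\}^s}F(n+\omega\cdot h).$$
We use the terminology of \cite{GT2} for nilmanifolds $G/\Gamma$, with $G$ connected and simply connected. Part (i) below is the inverse theorem \cite{GTZ} in the relative form of \cite[Theorem 5.1]{DK}. Part (ii) is \cite[Corollary 11.6]{GT1}.

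\begin{theorem}\label{T:inv}
Let $I=\{1,\dots,N\}$, $s\ge2$ and $\delta>0$.

\noindent\textup{(i)} Suppose $|F|\le\nu$ on $I$, $\norm F_{U^s(I)}\ge\delta$, and $\norm{\nu-1}_{U^{2s}(I)}$ is small enough in terms of $s,\delta$. Then $|\E_{n\in I}F(n)\Phi(g^ng_0\Gamma)|\gg_{s,\delta}1$ for a nilsequence with $\norm\Phi_{\rm Lip}\ll_{s,\delta}1$ on one of finitely many $(s-1)$-step nilmanifolds depending on $s,\delta$.

\noindent\textup{(ii)} Conversely, such a correlation together with $\E_I|F|\ll1$ implies $\norm F_{U^s(I)}\gg_{s,\delta}1$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 2.9]{GT2}}]\label{T:GT}
Let $G/\Gamma$ have bounded dimension and degree and a $\delta^{-1}$-rational Mal'cev basis, with $\delta<1/2$. Suppose a polynomial orbit $(g(t)\Gamma)_{1\le t\le T}$ is not $\delta$-equidistributed. Then there is a horizontal character $\xi\neq0$ of size $\delta^{-O(1)}$ such that, for each $j\ge1$, the coefficient of $t^j$ in $\xi\circ g$ is within $\delta^{-O(1)}T^{-j}$ of an integer.
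\end{theorem}

The following Vinogradov-type lemma comes from applying \cite[Lemma 4.5]{GT2} in each variable; see also \cite[\S2]{GTe}.

\begin{lemma}\label{L:vin}
Let $P=\sum\theta_\alpha n^\alpha$ be a real polynomial of bounded degree in boundedly many variables. Suppose $\norm{P(n)}\le\vartheta$ for a proportion $\delta<1/2$ of the integer points of $\prod[-N_i,N_i]$, where all $N_i$ and $1/\vartheta$ exceed a large power of $1/\delta$. Then some positive integer $q\le\delta^{-O(1)}$ satisfies $\norm{q\theta_\alpha}\le\delta^{-O(1)}\vartheta\prod N_i^{-\alpha_i}$ for all $\alpha$.
\end{lemma}

\begin{definition*}
A \emph{cell} $\cP$ is the set of integer points $(a,b)\equiv(a_0,b_0)\pmod q$ in a rectangle $\cR\subseteq(0,B^2]\times(B/L^2,B]$, where $q\le L^{O(1)}$.

Let $L\le M\le L^{O(1)}$. A function $h\ll1$ is \emph{$(M,A)$-minor} if $h=\one_\cP\cdot\Phi(g(\cdot)\Gamma)$, where:
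\begin{itemize}
\item $\cP$ is a cell with $q\le M$;
\item $G/\Gamma$ has bounded dimension and degree and an $M$-rational Mal'cev basis;
\item $\norm\Phi_{\rm Lip}\le M$ and $\int\Phi=0$;
\item $g\colon\Z^2\to G$ is polynomial and totally $M^{-A}$-equidistributed on $\cB$.
\end{itemize}
\end{definition*}

\begin{lemma}\label{L:fact}
Fix a filtered nilmanifold $G/\Gamma$, and fix $W$ and $A$. Let $\norm\Phi_{\rm Lip}\ll1$, let $g\colon\Z^2\to G$ be polynomial, and let $F$ be the restriction of $\Phi(g(\cdot)\Gamma)$ to a class modulo $W$ in a convex set $\Omega\subseteq\cB$. Then there are $L\le M\le L^{O_A(1)}$, a multiple $q\le M$ of $W$, and a partition of $(0,B^2]\times(B/L^2,B]$ into rectangles, giving at most $M$ cells of modulus $q$, such that
$$\sum_{(a,b)}\Big|F-\sum_\cP(c_\cP\one_\cP+h_\cP)\Big|\ll B^3/L^2.$$
Here the $c_\cP\ll1$ are constants, and $h_\cP$ is $(M,A)$-minor and supported on $\cP$.
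\end{lemma}

\begin{proof}
This is the deduction in \cite[\S2]{GT3}, in two variables. Apply \cite[Theorem 10.2]{GT2} with initial parameter $L^2$. It is valid here since both sides of $\cB$ exceed every power of $L$; see \cite{GTe}. It writes $g$ as a product of a smooth, a totally equidistributed and a rational sequence. Take $q$ divisible by $W$ and by the period of the rational factor. Take the rectangles so small that the smooth factor varies by $O(L^{-2})$ on each, and that those meeting $\partial\Omega$ have total area $O(B^3/L^2)$. On each cell freeze these two factors, conjugate by the rational one, and subtract the mean over the resulting subnilmanifold. All complexities are bounded by a power, independent of $A$, of the factorization parameter. We call this power $M$.
\end{proof}

\section{Main estimates}

We regard a function of $(a,b)\in\cB$ as a function of $\zeta\in\Z[i]$ supported on the points $\zeta=a+ib^2$. We compare $\one_\cP$ with the dense weight
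$$\widetilde\one_\cP(a+iv)=\frac1{2\sqrt v}\quad\text{if }(a,\sqrt v)\in\cR\text{ and }(a,v)\equiv(a_0,b_0^2)\ (\mathrm{mod}\ q),$$
which is zero otherwise. Fix a small $\varepsilon>0$.

\subsection{Linear sums over a cell}
The first estimate adapts \cite[\S3]{FI} to cells.

\begin{lemma}\label{L:typeI}
For all sufficiently small $c=c(\varepsilon)>0$ the following holds. Let $\fe$ be squarefree with $\Nm\fe\le x^c$. Let $\gamma(\fe)$ be the density in $\Z^2$ of the pairs $(a,b)\equiv(a_0,b_0)\pmod q$ with $\fe\mid a+ib^2$. Then, for $H=\one_\cP$ and for $H=\widetilde\one_\cP$,
$$\sum_\fw\Big|\sum_{\fw\fe\mid\zeta}H(\zeta)-\frac{\gamma(\fe)\operatorname{area}(\cR)}{\Nm\fw}\Big|\ll B^3x^{-20c},$$
where $\fw$ runs over primitive ideals prime to $q\Nm\fe$ with $\Nm\fw\le2x^{3/4-\varepsilon}$.
\end{lemma}

\begin{proof}
Split into classes modulo $Q=q\Nm\fe$. For $\widetilde\one_\cP$ the relevant classes also have density $\gamma(\fe)$. Counting lattice points gives the error $O(Q^2L^2B(\Nm\fw)^{-1/2})$ for each $\fw$, which suffices.

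For $\one_\cP$, replace the cutoff in $a$ by a function $\phi$ that is smooth at scale $B^2/Z$, where $Z=x^{\varepsilon/4}$. By the divisor bound this costs $B^3x^{o(1)}/Z$. Let $\fw$ correspond to $(m,\rho)$ with $D<m\le2D$, and choose $\rho^*\equiv\rho\ (m)$, $\rho^*\equiv0\ (Q)$. Poisson summation gives
$$\sum_{\substack{a\equiv a_1\,(Q)\\ a\equiv\rho b^2\,(m)}}\phi(a)=\sum_ke\Big(\frac{\rho^*kb^2}{mQ}+\frac{ka_1\overline m}Q\Big)\int\phi(mQu)e(-ku)\,du.$$
The term $k=0$ yields the main term. Terms with $|k|>x^{c}ZDQ/B^2$ are negligible, and the integral is over $|u|\ll B^2/D$. Fix $u$ and the classes of $m$ and $kb^2$ modulo $Q$. Writing $kb^2=n_0+Qn$, the first phase becomes $e(\rho n/m)$ times a factor independent of $k,b$. By Cauchy--Schwarz and Theorem~\ref{T:FI}(i), the non-zero frequencies contribute
$$\ll x^{O(c)}\,\frac{B^2}D\,D^{1/2}(ZD)^{1/2}(ZD/B)^{1/2}\ll B^3x^{-\varepsilon/4+O(c)}.\qedhere$$
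\end{proof}

\subsection{Bilinear sums and lattices}
Let $x^{1/4+\varepsilon}\le N\le x^{1/2-\varepsilon}$, and let $\cZ$ be the set of primitive $z$ with $N<|z|^2\le2N$. Let $|\alpha|,|\beta|\le1$ with $\beta$ supported on $\cZ$, and let $h\ll1$ be supported on a cell. Put
$$\mathfrak B(h)=\sum_{w,z\in\Z[i]}\alpha(w)\beta(z)h(wz),\qquad
\mathfrak D=\sum_{z_1,z_2}\beta(z_1)\overline{\beta(z_2)}\sum_wh(wz_1)\overline{h(wz_2)}.$$
Then $|\mathfrak B(h)|^2\ll(x/N)\mathfrak D$, so we must show that $\mathfrak D$ is small compared with $NB^2$.

The pairs with $\Delta=0$ have $z_1=\pm z_2$ and contribute $B^3x^{o(1)}$, which is negligible. Let $\Delta\ne0$. The equations $wz_j=a_j+ib_j^2$ give
\begin{equation}\label{E:w}
w=(b_2^2\overline{z_1}-b_1^2\overline{z_2})/\Delta.
\end{equation}
By \eqref{E:t}, this is a Gaussian integer exactly when $b=(b_1,b_2)$ satisfies
\begin{equation}\label{E:cong}
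b_2^2\equiv tb_1^2\pmod\Delta.
\end{equation}
Each $a_j=a_j(b)$ is a quadratic form with coefficients $O(N/|\Delta|)$.

For $k,l\ge1$ put $\Delta_k=|\Delta|/(\Delta,k^2)$. For each root of $\omega^2\equiv t\pmod{\Delta_k}$ define the lattice
$$\cL_{k,l,\omega}=\{k(c_1,c_2):\ l\mid c_1,\ l\mid c_2,\ c_2\equiv\omega c_1\ (\mathrm{mod}\ \Delta_k)\}.$$
Its points satisfy \eqref{E:cong}, and its covolume lies between $|\Delta|$ and $(kl)^2|\Delta|$.

\begin{lemma}\label{L:lat}
Let $E\ge L$ be a fixed power of $L$. Up to an error $O(NB^2L^{O(1)}E^{-1/3})$, with an absolute exponent of $L$,
$$\mathfrak D=\sum_{kl\le E}\mu(l)\sum_{|\Delta|>N/E}\beta(z_1)\overline{\beta(z_2)}\sum_\omega\sum_{b\in\cL_{k,l,\omega}}h(a_1(b),b_1)\overline{h(a_2(b),b_2)}.$$
Choose a shortest non-zero vector $v$ in each lattice of this sum. Counted with multiplicity, the lattices with $|v|\le V$ and $n\mid v$ number $O(E^{O(1)}NV^2n^{-3/2})$. In particular there are $O(E^{O(1)}N^2)$ lattices in all, and
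\begin{equation}\label{E:short}
\sum(1+B/|v|)\ll NB^2x^{-\varepsilon/3}.
\end{equation}
\end{lemma}

\begin{proof}
The vectors $(r_1,r_2)$ and $(s_1,s_2)$ form a basis of the lattice $\{u_2\equiv tu_1\ (\Delta)\}$. A symmetric convex body $\mathcal K$ contains $O(\operatorname{area}(\mathcal K)/|\Delta|)$ such bases. Indeed, if it contains one, then it contains at most that many lattice points, and the longer vector of a basis, in the norm defined by $\mathcal K$, determines the other up to $O(1)$ choices. Hence:
\begin{enumerate}
\item[(a)] each $(\Delta,t)$ comes from $O(N/|\Delta|)$ pairs $(z_1,z_2)$, and each $\Delta$ from $O(N)$ pairs;
\item[(b)] given also $b$ with $b_1>B/L^2$, only $O(L^4)$ of these pairs have $|w|^2\ll x/N$.
\end{enumerate}
For (b), note that \eqref{E:w} confines the basis to a body of area $O(|\Delta|B^2/b_1^2)$.

Given $\Delta$ and $b$, at most $\gcd(b_1^2,b_2^2,\Delta)$ units $t$ satisfy \eqref{E:cong}. Sorting $b$ by $k=\gcd(b_1,b_2)$, we get
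\begin{equation}\label{E:gcd}
\sum_{0<|\Delta|\le D}\tau(\Delta)\sum_{\substack{0<|b|\le V\\ n\mid b}}\gcd(b_1^2,b_2^2,\Delta)\ll DL^{O(1)}\sum_{n\mid k}\frac{V^2\tau(k)^{O(1)}}{k^2}\ll\frac{DV^2L^{O(1)}}{n^{3/2}}.
\end{equation}
With (b), this disposes of $|\Delta|\le N/E$.

If a solution $b$ of \eqref{E:cong} has $\gcd(b_1,b_2)=k$, it lies in $\cL_{k,1,\omega}$ for exactly one $\omega$. By M\"obius inversion, the indicator of the non-zero solutions is therefore $\sum_{k,l,\omega}\mu(l)\one_{\cL_{k,l,\omega}}$. There are $O(\tau(\Delta))$ roots $\omega$, so (b) and \eqref{E:gcd} with $n=kl$ dispose of $kl>E$. The count of lattices follows from (a) and \eqref{E:gcd}, since $v$ satisfies \eqref{E:cong}. Finally $|v|\ll E\sqrt N$ by Minkowski's theorem, and a dyadic decomposition bounds \eqref{E:short} by $E^{O(1)}N^{3/2}B$.
\end{proof}

\subsection{Minor functions}

\begin{proposition}\label{P:minor}
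Let $h$ be $(M,A)$-minor, with $A$ large in terms of the dimension and degree. Then
$$\sum_{\Nm\fd\le x^{1/3}}\Big|\sum_{\fd\mid\zeta}h(\zeta)\Big|\ll B^3M^{-4}\qquad\text{and}\qquad\mathfrak B(h)\ll B^3M^{-4}.$$
\end{proposition}

In this subsection $K$ denotes a power $M^{O(1)}$ whose exponent may grow from line to line but does not depend on $A$ or $\varepsilon$. \emph{Many} means a proportion at least $1/K$. Since $\sum_{m\le Y}\tau(m)^2\ll Y(\log 2Y)^3$, many of the primitive ideals of norm at most $Y\le x$ account for at least $Y/K$ distinct norms.

We write $B=CT$, where $C$ and $T$ will both exceed a fixed power of $x$. The monomial $a^jb^l$ has \emph{weight} $d=2j+l$. Its coefficient $\theta$ is \emph{$K$-rational} if $\norm{q\theta}\le KB^{-d}$ for some integer $1\le q\le K$. We write $P^{(d)}$ for the part of a polynomial $P$ of weight $d$.

An \emph{arc} is a pair $\gamma(t)=(a+a't+ut^2,\,b+vt)$ of integer polynomials whose coefficients of $t^j$ are $O(KB^2T^{-j})$ and $O(KBT^{-j})$ respectively. Its \emph{direction} is $(u,v)$.

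\begin{lemma}\label{L:arc}
Suppose each member of a finite family consists of two arcs $\gamma_1,\gamma_2$ and an interval $I\subseteq[-KT,KT]$ with
$$\Big|\sum_{t\in I}h(\gamma_1(t))\overline{h(\gamma_2(t))}\Big|\ge T/K.$$
Then there are real polynomials $P_1,P_2$ of bounded degree without constant term, and a subfamily with many members, such that:

\noindent\textup{(i)} some coefficient of $P_1$ or $P_2$ is not $M^{c_1A}$-rational, where $c_1>0$ is independent of $A$;

\noindent\textup{(ii)} if all coefficients of weight greater than $d\ge1$ are $K$-rational, then for some $1\le q\le K$ the directions of every member of the subfamily satisfy
$$\big\|qP_1^{(d)}(u_1,v_1)+qP_2^{(d)}(u_2,v_2)\big\|\le KT^{-d}.$$
Monomials with $K$-rational coefficients may be deleted here. The same holds with one arc and one polynomial.
\end{lemma}

\begin{proof}
The $t\in I$ for which both arcs lie in the cell form at most $K$ progressions. Apply Theorem~\ref{T:GT} to $(g\circ\gamma_1,g\circ\gamma_2)$ and the mean zero function $\Phi\otimes\overline\Phi$, on a progression where the sum is large. Return to the variable $t$ and clear denominators. We get a horizontal character $(\xi_1,\xi_2)\ne0$ of size at most $K$ such that, for $j\ge1$, the coefficient of $t^j$ in $\xi_1\circ g\circ\gamma_1+\xi_2\circ g\circ\gamma_2$ is within $KT^{-j}$ of an integer. Many members give the same character. Let $P_i$ be $\xi_i\circ g$ without its constant term.

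If (i) failed, a multiple of size $M^{O(c_1A)}$ of a non-zero $\xi_i$ would be nearly constant along $g$ on a sub-box of relative size $M^{-O(c_1A)}$. For small $c_1$ this contradicts total equidistribution.

For (ii), monomials of weight less than $d$ do not contribute to $t^d$. After multiplication by a common denominator, those with $K$-rational coefficients contribute $O(KT^{-d})$ modulo $1$. A monomial of weight $d$ contributes its value at the direction.
\end{proof}

In the next lemma, a polynomial is known to be nearly constant on only about $C$ points of a box with $C^3$ points.

\begin{lemma}\label{L:dioph}
Let $P(u,v)=\sum_{j\le J}\theta_ju^jv^{d-2j}$ with $d\ge1$ and $2J\le d$. Suppose that for at least $C^2/K$ primitive ideals $(m,\rho)$ with $C^2/K\le m\le KC^2$, there are $\theta^*\in\R$ and at least $C/K$ integer pairs $(u,v)$ satisfying
$$|u|\le KC^2,\quad|v|\le KC,\quad u\equiv\rho v^2\ (\mathrm{mod}\ m),\quad\norm{P(u,v)-\theta^*}\le KT^{-d}.$$
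Here $\theta^*$ may depend on the ideal. Then $\theta_J$ is $K$-rational.
\end{lemma}

\begin{proof}
\emph{Differencing.} Fix an ideal. By pigeonholing, assume that $u$ lies in an interval of length $m/10$. Then $u$ is a function of $v$, defined on at least $C/K$ integers. By Cauchy--Schwarz, for many $(e_1,\dots,e_d)\in[-KC,KC]^d$ its domain contains a cube $\{v_0+\omega\cdot e:\omega\in\{0,1\}^d\}$.

On this cube the third differences of $u$ are multiples of $m$ smaller than $m$, so they vanish. The second differences $D_{il}$ are the absolutely least residues of $2\rho e_ie_l$ modulo $m$. Thus $u$ is a quadratic polynomial in $\omega$ with leading part $\sum_{i<l}D_{il}\omega_i\omega_l$. The alternating sum of $P$ over the cube is the coefficient of $\omega_1\cdots\omega_d$, namely
$$H=\sum_{j\le J}j!\,(d-2j)!\,\theta_j\sum_{\mathcal M}\ \prod_{\{i,l\}\in\mathcal M}D_{il}\prod_{i\text{ unmatched}}e_i,$$
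where $\mathcal M$ runs over the sets of $j$ disjoint pairs in $\{1,\dots,d\}$. We have $\norm H\le KT^{-d}$ for many $(m,\rho,e_1,\dots,e_d)$.

\emph{Removing one pair.} Suppose $J\ge1$. For fixed $m,\rho,e_2,\dots,e_d$, the quantity $H$ is a linear form $\ell$ evaluated at $(e_1,D_{12},\dots,D_{1d})$. This vector belongs to the lattice
$$\cL=\{(n,n_2,\dots,n_d)\in\Z^d:\ n_l\equiv2\rho e_ln\ (\mathrm{mod}\ m)\}.$$
Measure lengths in the coordinates $(n/C,n_2/m,\dots,n_d/m)$, so that $\cL$ has covolume $1/C$. For many $(m,\rho,e_2,\dots,e_d)$, we have $\norm\ell\le KT^{-d}$ at $C/K$ or more points of $\cL$ of length at most $K$.

Put $V=C^{1/(10d)}$. We claim that for all but a proportion $O(C^{-1/2})$ of the choices of $(m,\rho,e_2,\dots,e_d)$, the dual lattice has no non-zero vector shorter than $V$. Such a vector gives integers $|k_l|\le V$, not all zero, such that $k=\sum_{l\ge2}k_le_l$ satisfies $\norm{2\rho k/m}\le V/C$. Fix the $k_l$. Then $k=0$ for a proportion $O(1/C)$ of the $e_l$. If $k\ne0$, then $2\rho k\equiv k'\pmod m$ with $|k'|\le KVC$, so $m$ divides the positive integer $4k^2+k'^2$. For given $k$ this allows $VCx^{o(1)}$ ideals. Summing over the $k_l$ proves the claim.

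For the remaining choices, Mahler's transference theorem shows that a reduced basis $\mathbf b_1,\dots,\mathbf b_d$ of $\cL$ has lengths $O(1/V)$. The points of length at most $K$ have coordinates bounded by $N_i=K/|\mathbf b_i|$ in this basis. Here $N_i\gg V$ and $\prod N_i\le KC$. Lemma~\ref{L:vin} gives $q\le K$ with $\norm{q\ell(\mathbf b_i)}\le KT^{-d}/N_i$. The vector $(0,m,0,\dots,0)$ lies in $\cL$ and has length $1$, so
$$\norm{q\,m\,\partial H/\partial D_{12}}=\norm{q\,\ell(0,m,0,\dots,0)}\le KT^{-d}.$$
After pigeonholing $q$, this holds for many $(m,\rho,e_3,\dots,e_d)$.

\emph{Conclusion.} The expression $qm\,\partial H/\partial D_{12}$ has the same shape as $H$, with indices $3,\dots,d$ and at most $J-1$ pairs. After $J$ steps we obtain
$$\norm{q\theta_Jm^Je_{2J+1}\cdots e_d}\le KT^{-d}$$
for some $q\le K$ and many $(m,e_{2J+1},\dots,e_d)$. By Lemma~\ref{L:vin}, some $q'\le K$ satisfies $\norm{q'\theta_J}\le KT^{-d}C^{-d}=KB^{-d}$.
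\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:minor}]
In each case we assume that the sum is at least $B^3/K$ and construct a family of arcs. We then show that all coefficients in Lemma~\ref{L:arc} are $K$-rational, by descending induction on the weight and, within each weight, on the exponent of $a$. For large $A$ this contradicts Lemma~\ref{L:arc}(i).

\emph{The linear sum.} Take $T=B^{1/10}$. Write $\fd=r\fw$ with $r\ge1$ and $\fw=(m,\rho)$ primitive. If $\fd\mid a+ib^2$, then $r\mid b^2$, and $b$ determines $a$ modulo $rm$. So the inner sum is $O(B^3r^{-3/2}/m)$. Hence there are $r\le K$ and $Y$ such that, for many $\fw$ with $Y\le m<2Y$, the inner sum is at least $B^3/(KY)$ in size.

For such $\fw$, take any $1\le v\le C$ and $1\le u\le C^2$ with $u\equiv\rho v^2\pmod m$. Let $u'(b)$ be the least non-negative residue of $2\rho bv$ modulo $m$. For each $t$, the map
$$(a,b)\mapsto\big(a+ru'(b)t+r^2ut^2,\ b+rvt\big)$$
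permutes the integer solutions of $\fd\mid a+ib^2$. Average over $1\le t\le T$. At most $KB^3/Y$ starting points contribute, so some arc of direction $(r^2u,rv)$ has sum at least $T/K$ in size.

Apply Lemma~\ref{L:arc}, with one arc, to the family indexed by $(\fw,u,v)$. Let $\theta$ be the next coefficient in the induction, that of $a^Jb^{d-2J}$. For fixed $\fw,v$ write $u=u_0+mk$, where $k$ runs over a range of length $\asymp C^2/Y\gg B^{2/5}$. Lemma~\ref{L:vin} in the variable $k$ gives
$$\norm{q\theta m^Jv^{d-2J}}\le KT^{-d}(Y/C^2)^J$$
for some $q\le K$ and many $(m,v)$. Apply Lemma~\ref{L:vin} in $(m,v)$, or in $v$ alone with $m$ fixed if $Y\le K$. It follows that $\theta$ is $K$-rational.

\emph{The bilinear sum.} Take $C=\sqrt N$, so that $T\ge x^{\varepsilon/2}$ and $\mathfrak D\ge N^2T^2/K$. Apply Lemma~\ref{L:lat} with $E\le K$ large enough. Each lattice has $O(ET^2+B/|v|+1)$ points in $[0,B]^2$. By the counts in that lemma we may discard the lattices with $|v|<C/K$ or $\gcd(v_1,v_2)>K$.

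At least $N^2/K$ of the remaining lattices have inner sum at least $T^2/K$ in size. A pair $(z_1,z_2)$ carries $O(E^2\tau(\Delta))$ lattices, so by (a) and Cauchy--Schwarz these come from at least $N^2/K$ pairs. Choose one lattice for each pair. Its points in $[0,B]^2$ lie on at most $KT$ lines $b+\Z v$, and on one of them the sum is at least $T/K$ in size. This gives two arcs
$$\gamma_j(t)=(a_j(b+tv),\ b_j+tv_j).$$
Their directions satisfy $u_j+iv_j^2=wz_j$, where $w\in\Z[i]$ is given by \eqref{E:w} with $v$ in place of $b$.

We have $|w|\le KC$ by \eqref{E:w}, and $|w|\gg|v|^2/C\ge C/K$. Any rational integer dividing $w$ divides $\gcd(v_1,v_2)^2$. So the primitive part $(m,\rho)$ of $w$ satisfies $C^2/K\le m\le KC^2$, and $u_j\equiv\rho v_j^2\pmod m$. In particular, at most $KC$ directions $(u_j,v_j)$ are compatible with a given $w$.

The subfamily from Lemma~\ref{L:arc} has at least $C^4/K$ members, each determined by $w$ and its two directions. There are at most $KC^2$ values of $w$. Hence, for at least $C^2/K$ values of $w$, one direction $(u_2,v_2)$ occurs with at least $C/K$ directions $(u_1,v_1)$. These $w$ give at least $C^2/K$ primitive ideals. Lemma~\ref{L:arc}(ii) now provides the hypothesis of Lemma~\ref{L:dioph} for $qP_1^{(d)}$, with its known $K$-rational terms deleted and with $\theta^*=-qP_2^{(d)}(u_2,v_2)$. So the next coefficient of $P_1$ is $K$-rational. The argument for $P_2$ is symmetric.
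\end{proof}

\subsection{Bilinear sums over a cell}

\begin{definition*}
A function $\beta$ on the primary elements of $\cZ$, with $|\beta|\le1$, is \emph{balanced} if for every $A$
$$\sum_{z\in\mathcal K,\ z\equiv z_0\,(Q)}\beta(z)\sigma(z)^j\ll_ANL^{-A}\qquad(j=0,1),$$
uniformly over convex sets $\mathcal K$ and classes to moduli $Q\le L^A$.
\end{definition*}

The proof of the next result follows the plan of \cite[\S\S10--17]{FI}.

\begin{proposition}\label{P:major}
If $\beta$ is balanced, then $\mathfrak B(\one_\cP)$ and $\mathfrak B(\widetilde\one_\cP)$ are $O_A(B^3L^{-A})$ for every $A$.
\end{proposition}

\begin{proof}
For fixed $w$, the function $z\mapsto\widetilde\one_\cP(wz)$ is a function of $z$ modulo $q$ times a superposition, of total mass $O(L^2/B)$, of indicators of convex sets. This proves the second bound.

For the first, we may fix the sign of $\operatorname{Re}z$ and its class modulo $8$. Below, $E,E_1,\dots,E_5$ are powers of $L$, each sufficiently large in terms of $A$, $q$ and its predecessors. By (a), $\sum_{z_1,z_2}\tau(\Delta)^j\ll_jN^2L^{O_j(1)}$. So Cauchy--Schwarz lets us discard any set of pairs whose proportion is a sufficiently negative power of $L$, even with divisor weights present.

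Apply Lemma~\ref{L:lat} and fix $k,l$. Write $|\Delta|=\Delta_0\Delta'$, where $\Delta'$ is the largest divisor prime to $2qkl$. The congruences defining $\cP$ are constant on cosets of $q\cL_{k,l,\omega}$. The conditions $(a_j(b),b_j)\in\cR$ define a region $\mathcal A\subseteq[0,B]^2$ bounded by $O(1)$ conic arcs. Count lattice points and use the Chinese remainder theorem. Up to errors covered by \eqref{E:short}, the sum over $\omega$ and $b$ equals
$$\frac{\operatorname{area}(\mathcal A)}{|\Delta|}\ \vartheta(z_1,z_2)\ R(t,\Delta'),\qquad R(t,\Delta')=\#\{\omega\ (\mathrm{mod}\ \Delta'):\omega^2\equiv t\}.$$
Here $\vartheta\ll\Delta_0^2$ depends only on $\Delta_0$ and on $z_1,z_2$ modulo $q\Delta_0$.

The pairs with $\Delta_0>E_1$ have proportion $O((qE)^{O(1)}E_1^{-1/2})$, and we discard them. We have
$$R(t,\Delta')=\sum_{d\mid\Delta'}\mu^2(d)\Big(\frac td\Big)=\sum_{u^2d\mid\Delta'}\mu(u)\Big(\frac td\Big).$$
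Replacing $d$ by $\Delta'/(u^2d)$ when $d>\sqrt N$, we obtain
\begin{equation}\label{E:flip}
R(t,\Delta')=\sum_u\mu(u)\Bigg(\sum_{\substack{u^2\mid n\mid\Delta'\\ n\le u^2\sqrt N}}\Big(\frac tn\Big)+\Big(\frac t{\Delta'}\Big)\sum_{\substack{u^2\mid n\mid\Delta'\\ n<\Delta'/\sqrt N}}\Big(\frac tn\Big)\Bigg).
\end{equation}
We discard $u>E_2$, which occurs for a proportion $O(1/E_2)$ of the pairs.

Now fix $\Delta_0$, and place $z_1,z_2$ in classes modulo $2qkl\Delta_0$ and in squares of side $\sqrt N/E_3$. Discard the pairs of squares that cross the boundary $|\Delta|=N/E$. On the others, $\operatorname{area}(\mathcal A)/|\Delta|$ is constant up to $O(B^2N^{-1}E^{O(1)}E_3^{-1/2})$. The cutoff $\Delta'/\sqrt N$ may also be made constant. Doing so affects only terms with $\Delta'/n=\sqrt N(1+O(E/E_3))$, and by (a) there are $O(N^2E/E_3)$ such triples $(z_1,z_2,n)$ in total. By Lemma~\ref{L:spin}, $\big(\frac t{\Delta'}\big)$ is a constant times $\sigma(z_1)\sigma(z_2)$.

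It therefore suffices to prove, for every $A'$, that
\begin{equation}\label{E:jac}
\sum_{n\le N^{2/3},\ n\text{ odd}}\Big|\sum_{z_1,z_2:\ n\mid\Delta}\beta_1(z_1)\beta_2(z_2)\Big(\frac tn\Big)\Big|\ll_{A'}N^2L^{-A'},
\end{equation}
where $\beta_1$ and $\overline{\beta_2}$ are restrictions of $\beta$ or $\beta\sigma$ to a square and a class.

Write $n=n_1n_2$, where $n_1$ is composed of primes dividing $r_1$ and $(n_2,r_1)=1$. By \eqref{E:t}, the primes of $n_1$ also divide $r_2$, and $(n_2,r_2)=1$. If $n_1>E_4$, then $\gcd(r_1,r_2)$ or some square divisor of $\Delta$ exceeds $E_4^{1/2}$, so these terms can be discarded. Fix $n_1\le E_4$ and the classes of $z_1,z_2$ modulo $n_1$.

If $n_2\le E_5$, fix also the classes modulo $n_2$, and use that $\beta$ is balanced. Otherwise the inner sum is, up to sign,
$$\sum_{a\,(n_2)}\ \prod_{j=1,2}\ \sum_{s_j\equiv ar_j\,(n_2)}\beta_j(r_j+is_j)\Big(\frac{r_j}{n_2}\Big).$$
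Decompose dyadically, and apply Cauchy--Schwarz and Theorem~\ref{T:FI}(ii) with $R,S\ll\sqrt N$. The range $E_5<n_2\le N^{2/3}$ contributes $O(N^2L^{O(1)}E_5^{-1/2})$. This proves \eqref{E:jac}.
\end{proof}

Fix $\eta>0$ and boundedly many disjoint intervals $I_1,\dots,I_k\subseteq(x^\eta,x]$, with $k\ge1$. Let $\beta_0$ be the indicator of the primary $z\in\cZ$ whose norm is $p_1\cdots p_k$ with primes $p_i\in I_i$. With $c$ as in Lemma~\ref{L:typeI}, cut $(N,2N]$ into $\asymp x^c$ equal intervals. On primary $z$ put
$$\beta^\sharp(z)=\kappa(|z|^2)S_y(z).$$
Here $\kappa$ vanishes outside $(N,2N]$, and on each of the intervals it is the constant in $[0,1]$ that gives $\beta^\sharp$ and $\beta_0$ the same sum there.

\begin{lemma}\label{L:bal}
The restriction of $\beta_0-\beta^\sharp$ to $\cZ$ is balanced.
\end{lemma}

\begin{proof}
Only $O(Ny^{-1/2})$ of the $y$-rough $z$ are not primitive, so we ignore the restriction. We may assume that $8\mid Q$, and that $\mathcal K$ is a polar box bounded by two of our circles.

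For $\beta_0$, detect the class and the sector by characters $\psi$ with $\mathfrak f\le L^{O(1)}$. The Siegel--Walfisz theorem, applied to one prime factor, shows that $\beta_0$ is equidistributed among sectors and reduced primary classes. The fundamental lemma of the sieve shows the same for $\beta^\sharp$. Their radial masses agree, which settles $j=0$.

For $j=1$, the sum of $\beta_0\psi\sigma$ is a sum of $\lambda(p_1\cdots p_k)$. Theorem~\ref{T:FI}(iii) gives a power saving: use the first bound if $k=1$, and the second, after separating variables by Perron's formula, if $k\ge2$.

In $\beta^\sharp$, replace $S_y$ by an upper bound sieve of level $x^c$, at negligible cost. Fix an annulus, a sieve divisor $\fe$ and $r$. Then $s$ runs over progressions modulo $Q'=Q\Nm\fe$. By the P\'olya--Vinogradov inequality, $\big(\frac s{|r|}\big)$ has sum $O(N^{1/4}L)$ on each, unless $|r|$ is a square times a divisor of $Q'$. There are $O(\tau(Q')N^{1/4})$ such $r$. The total is $O(N^{3/4}x^{O(c)})$.
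\end{proof}

\section{Proof of the uniformity theorem}\label{S:unif}

Put $\Lambda_q(a,b)=q^2/\varphi_*(q)$ if $(\Psi(a,b),q)=1$, and $\Lambda_q(a,b)=0$ otherwise.

\begin{proposition}\label{P:nil}
For $F$ as in Lemma~\ref{L:fact}, there is a multiple $q\le L^{O(1)}$ of $W$ such that
$$\sum_{a,b}\Big(\frac\pi4\Lambda'(a^2+b^4)-\Lambda_q(a,b)\Big)F(a,b)=o(B^3),$$
uniformly in $\Phi$, $g$ and $\Omega$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{L:fact} with $A$ as in Proposition~\ref{P:minor}, and put
$$U_0=\sum_\cP c_\cP(\one_\cP-\widetilde\one_\cP),\qquad U=U_0+\sum_\cP h_\cP,\qquad\varpi=\sum_\cP(\one_\cP+\widetilde\one_\cP).$$
Then $|U_0|,|U|\ll\varpi$. We shall prove
\begin{equation}\label{E:goal}
\sum_{\zeta\text{ prime}}U(\zeta)=o(B^3/L).
\end{equation}
This suffices. Indeed, $a^2+b^4$ is prime exactly when $a+ib^2$ is, and $\log|\zeta|^2\sim\log x$ on the support of $\varpi$. By Siegel--Walfisz, $\frac\pi4\log x\sum_{\zeta\text{ prime}}\widetilde\one_\cP(\zeta)$ is $(1+o(1))\sum_\cP\Lambda_q$, up to a negligible error. Finally $\Lambda_q$ is constant on cells, so $\sum h_\cP\Lambda_q$ is negligible by Proposition~\ref{P:minor}.

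\emph{Step 1: upper bounds.} Let $y\le Y\le x^c$. The fundamental lemma of the sieve \cite[Chapter 6]{IK} gives $S_Y^-\le S_Y\le S_Y^+$, where $S_Y^\pm(\zeta)=\sum_{\fe\mid\zeta}\lambda_\fe^\pm$ and $|\lambda_\fe^\pm|\le1$. The weights are supported on squarefree $\fe$ of norm at most $x^c$ whose prime factors have norm at most $Y$. Let $\fw$ run over any set of primitive $Y$-rough ideals of norm at most $2x^{3/4-\varepsilon}$. By Lemma~\ref{L:typeI},
\begin{align}
\sum_\fw\sum_{\fw\mid\zeta}S_Y^+\varpi&\ll\frac{B^3}{\log Y}\sum_\fw\frac1{\Nm\fw}+B^3x^{-c},\label{E:ub}\\
\sum_\fw\sum_{\fw\mid\zeta}(S_Y^+-S_Y^-)\varpi&\ll e^{-c\log x/\log Y}\frac{B^3}{\log Y}\sum_\fw\frac1{\Nm\fw}+B^3x^{-c}.\label{E:fl}
\end{align}
When $\Nm\fw\le x^{7/10}$, we may use an absolute value $c_0\le1/20$ for $c$, and absolute implied constants.

The $\zeta$ divisible by a rational prime greater than $\sqrt y$ have $\varpi$-mass $O(B^3y^{-1/3})$. Each $\zeta$ has $O_\eta(1)$ divisors that are $x^\eta$-rough. So we may include or omit such $\zeta$ freely below, and take all rough factors to be primitive.

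\emph{Step 2: bilinear sums.} Let $\beta_0$ be as in Lemma~\ref{L:bal}. Let $|\alpha|\le1$ be a function on primitive $x^\eta$-rough ideals. We claim that
\begin{equation}\label{E:II}
\sum_{w,z}\alpha(w)\beta_0(z)U(wz)\ll B^3L^{-3}.
\end{equation}
Proposition~\ref{P:minor} handles the $h_\cP$. Proposition~\ref{P:major} handles $U_0$ with $\beta_0-\beta^\sharp$ in place of $\beta_0$. What remains is
$$\sum_\fw\alpha(\fw)\sum_{\fw\mid\zeta}\kappa(|\zeta|^2/\Nm\fw)\,S_y(\zeta)U_0(\zeta).$$
Replace $S_y$ by $S_y^+$ using \eqref{E:fl}. Cut each side of each rectangle into $\asymp x^{3c}$ equal parts. For each $\fw$, the factor $\kappa$ is constant on all but a proportion $O(x^{-2c})$ of the small rectangles. Apply Lemma~\ref{L:typeI} to every small rectangle and every $\fe$. The main terms cancel wherever $\kappa$ is constant, and the total is $O(B^3x^{-c})$. This proves \eqref{E:II}.

\emph{Step 3: the sieve.} Choose $\varepsilon$ small, then $\eta<c_0$ small, and then $\delta<\varepsilon\eta$ small with $j_0=\eta/\delta\in\Z$. Put $j_1=[(1/4-4\varepsilon)/\delta]$ and $j_2=[1/(2\delta)]+1$. Write $S_{(j)}=S_{x^{j\delta}}$. On the support of $\varpi$, the function $S_{(j_2)}$ is the indicator of the primes.

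Let $n_j(\zeta)$ count the distinct prime ideal factors of $\zeta$ with norm in $(x^{j\delta},x^{(j+1)\delta}]$, and let $\chi_j=\min(n_j,1)$. For $J\subseteq[j_0,j_1)$ put $n_J=\prod_{j\in J}n_j$ and $\chi_J=\prod_{j\in J}\chi_j$. Call $J$ \emph{small} if $\sum_{j\in J}j\delta\le1/4+\varepsilon$. Call it \emph{critical} if it is not small but $J\setminus\{\min J\}$ is. We have $S_{(j+1)}=S_{(j)}(1-\chi_j)$. Expanding $S_{(j_1)}$, and grouping each set that is not small according to its critical subset of largest elements, gives
\begin{equation}\label{E:buch}
S_{(j_2)}=\sum_{J\text{ small}}(-1)^{|J|}\chi_JS_{(j_0)}+\sum_{J\text{ critical}}(-1)^{|J|}\chi_JS_{(\min J)}-\sum_{j_1\le j<j_2}\chi_jS_{(j)}.
\end{equation}
We sum this against $U$.

In the last sum, the terms with $j\delta\notin[1/4+\varepsilon,1/2-2\varepsilon]$ contribute $O(\varepsilon B^3/L)$. This is \eqref{E:ub} with $\fw$ prime and $Y=x^{c_0}$.

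In all other terms replace $\chi$ by $n$. This changes \eqref{E:buch} by $O_\eta(1)$, and only at $x^\eta$-rough $\zeta$ with two prime factors in the same range. Their product has norm at most $x^{7/10}$. For the last sum this holds because $\zeta$ must have a third prime factor, also of norm above $x^{j\delta}$. By \eqref{E:ub} the change contributes $O_\eta(\delta B^3/L)$.

The critical terms, and the remaining terms of the last sum, are now convolutions as in \eqref{E:II}, with $x^{1/4+\varepsilon}<|z|^2\le x^{1/2-\varepsilon}$. After dyadic decomposition they contribute $O_{\varepsilon,\eta,\delta}(B^3L^{-2})$.

The small terms have the form $\sum_{\fw\mid\zeta}\pm S_{x^\eta}(\zeta)$, over distinct $x^\eta$-rough $\fw$ of norm at most $x^{1/4+2\varepsilon}$. Here $\sum1/\Nm\fw\ll1/\eta$. By \eqref{E:fl}, replacing $S_{x^\eta}$ by $S^+_{x^\eta}$ costs $O(\eta^{-2}e^{-c_0/\eta}B^3/L)$. The resulting sum is $O(B^3L^{-3})$ by Lemma~\ref{L:typeI} and Proposition~\ref{P:minor}.

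Letting $B\to\infty$, and then $\delta$, $\eta$ and $\varepsilon$ tend to $0$ in this order, proves \eqref{E:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:unif}]
We may assume $s\ge2$. Let $R$ be a small power of $B$ depending on $s$, and let $\chi$ be smooth, supported on $[-1,1]$, with $\chi(0)=1$. For $(a,b)=Wn+r$ put
$$\nu(n)=c_\chi\frac{\varphi_*(W)}{W^2}\log R\,\Big(\sum_{\fd\mid a+ib^2}\mu(\fd)\chi\Big(\frac{\log\Nm\fd}{\log R}\Big)\Big)^2.$$
For $S\subseteq\{0,1\}^{2s}$, average $\prod_{\omega\in S}\nu(n+\omega\cdot h)$ over the cubes in $\cB_{w,r}$, by the Goldston--Y\i ld\i r\i m computation of \cite[Appendix D]{GT1}. The moduli are $R^{O_s(1)}$, so counts may be replaced by local densities. Let $p\ge w$. A divisibility condition by a squarefree $\fe\mid p$ at one vertex has density $1/\Nm\fe$. Conditions at two or more vertices have density $O(p^{-2})$, because distinct vertices are pairwise independent modulo $p$.

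The Euler product is therefore $1+O(1/w)$ times the product of the one-vertex Euler products. These are evaluated as in \cite{GT1}, with the Dedekind zeta function of $\mathbb Q(i)$ in place of Riemann's. For the right $c_\chi>0$ the average is $1+o_{B;w}(1)$. Hence $\norm{\nu-1}_{U^{2s}(\cB_{w,r})}=o_{B;w}(1)$. Also $\Lambda_{w,r}\ll_s\nu$, apart from the negligibly many points with $\Psi\le R$.

Suppose that the norm in the theorem exceeds some $\delta>0$ for arbitrarily large $w$ and, for each such $w$, arbitrarily large $B$. The map $n\mapsto n_1+3[B^2/W]n_2$ sends $\cB_{w,r}$ to a positive proportion of an interval, and preserves cubes in both directions. Extend $\nu$ by $1$ to this interval, and apply Theorem~\ref{T:inv}(i) with the majorant $(\nu+1)/2$. Then $(\Lambda_{w,r}-1)\one_{\Omega_{w,r}}$ has correlation $\gg_{s,\delta}1$ with a nilsequence whose complexity is independent of $w$.

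Real powers exist in $G$, so this nilsequence has the form $\Phi(g(a,b)\Gamma)$ with $g$ polynomial. By Proposition~\ref{P:nil}, the same correlation holds for
$$F_1(n)=\Big(\frac{\varphi_*(W)}{W^2}\Lambda_q(Wn+r)-1\Big)\one_{\Omega_{w,r}}(n).$$
Theorem~\ref{T:inv}(ii) gives $\norm{F_1}_{U^s(\cB_{w,r})}\gg_{s,\delta}1$.

On the other hand, the first term in the bracket has period $q\le L^{O(1)}$. It is a product of mean one local factors at the primes $p\mid q$, $p\ge w$. By pairwise independence, its product over any set of vertices has mean $\prod_p(1+O(p^{-2}))=1+O(1/w)$. The cubes in $\Omega_{w,r}$ are the lattice points of a convex body, so expanding the norm gives $\norm{F_1}_{U^s(\cB_{w,r})}=o_{B;w}(1)$. This is a contradiction.
\end{proof}

\section{Proof of the recurrence and convergence results}

We follow the comparison method of \cite{FHK,K}. The first lemma is a two-variable version of \cite[Lemma 3.5]{FHK}, proved by Bergelson's PET induction \cite{Be}. Write $T^v=\prod_iT_i^{v_i}$, and assume throughout that $\norm{f_j}_\infty\le1$.

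\begin{lemma}\label{L:pet}
Let $p_1,\dots,p_m$ be $\Z^\ell$-valued polynomials in $n\in\Z^2$ and integer parameters $u$. There is $s$ such that, uniformly over $u$, systems, boxes $I$ and real $F$ supported on $I$,
$$\Big\|\E_{n\in I}F(n)\prod_jT^{p_j(n,u)}f_j\Big\|_{L^2(\mu)}\ll\norm F_{U^s(I)}.$$
\end{lemma}

\begin{proof}
Remove the factors whose polynomial does not involve $n$. If none remain, take $s=1$. Otherwise consider the leading homogeneous parts in $n$, as polynomials in $(n,u)$, and record how many distinct ones there are in each degree. We induct lexicographically on this record, with higher degrees first.

Let $p_1$ have least degree. Square the norm, call the two variables $n+h$ and $n$, compose with $T^{-p_1(n,u)}$, and apply Cauchy--Schwarz. For each $h$ we get an average with weight $F(n+h)F(n)$ and polynomials $p_j(n+h,u)-p_1(n,u)$ and $p_j(n,u)-p_1(n,u)$. With $(u,h)$ as parameters, this family has a smaller record. So the square is
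$$\ll|I|^{-1}\sum_h\norm{F(\cdot+h)F}_{U^s(I)}\ll\norm F^2_{U^{s+1}(I)}$$
by H\"older's inequality.
\end{proof}

From now on $\Omega=\{a,b>0:a^2+b^4\le x\}$, which is convex.

\begin{proposition}\label{P:comp}
Let $Q_{i,j}\in\R[a,b]$ and $V(a,b)=\prod_j\big(\prod_iT_i^{[Q_{i,j}(a,b)]}\big)f_j$. Then $\E_{n\in\Omega_{w,r}}V(Wn+r)$ converges in $L^2(\mu)$ as $B\to\infty$, and
$$\max_{r\text{ admissible}}\norm{\E_{n\in\Omega_{w,r}}(\Lambda_{w,r}(n)-1)V(Wn+r)}_{L^2(\mu)}=o_{B;w}(1).$$
\end{proposition}

\begin{proof}
We use the suspension argument of \cite{K}, which goes back to Lesigne \cite{Le}. On $X\times[0,1)^{\ell m}$ define commuting measure preserving flows $S_{i,j}^t$. The map $S_{i,j}^t$ applies $T_i^{[t+u_{i,j}]}$ to the first coordinate and replaces $u_{i,j}$ by $\{t+u_{i,j}\}$. Lift the $f_j$ to this space. Expanding $Q_{i,j}$ in monomials shows that
$$\widehat V=\prod_j\Big(\prod_iS_{i,j}^{Q_{i,j}}\Big)f_j$$
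has integer polynomial iterates of commuting maps. Let $V_\delta$ be its average over $u\in[0,\delta]^{\ell m}$.

For fixed $\delta$, both assertions hold for $V_\delta$. The first is Walsh's theorem \cite{Wa,ZK} that polynomial multiple averages converge along F\o lner sequences. The second follows from Theorem~\ref{T:unif} and Lemma~\ref{L:pet}, with $W$ and $r$ as parameters. Moreover
$$|V-V_\delta|\le2\sum_{i,j}\one_{[1-\delta,1)}(\{Q_{i,j}\}).$$

If the non-constant coefficients of $Q_{i,j}$ are rational, its term vanishes for small $\delta$. Otherwise, majorize the term by a trigonometric polynomial in $Q_{i,j}$ of mean $O(\delta)$. By Weyl's theorem its average over $\Omega_{w,r}$ has limit $O(\delta)$. Inserting the weight $\Lambda_{w,r}$ changes this average by $o_{B;w}(1)$, by Theorem~\ref{T:unif} and Lemma~\ref{L:pet} applied to circle rotations. Now let $\delta\to0$.
\end{proof}

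All but $O(B^2)$ of the primes in $\F\cap[1,x]$ have only one representation as $a^2+b^4$. So, for fixed $w$ and any bounded sequence $v(p)$ in a normed space, the asymptotic formula of \cite{FI} gives
\begin{equation}\label{E:avg}
\E_{p\in\F\cap[1,x]}v(p)=\E_{r\text{ admissible}}\,\E_{n\in\Omega_{w,r}}\Lambda_{w,r}(n)\,v(\Psi(Wn+r))+o(1).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:conv}]
Take $Q_{i,j}=q_{i,j}\circ\Psi$. By \eqref{E:avg} and Proposition~\ref{P:comp}, the averages differ by $o_{B;w}(1)$ from averages that converge for each fixed $w$. Hence they are Cauchy in $L^2(\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:rec}]
Take $r=(1,0)$. The polynomials $P_{i,j}(n)=q_{i,j}(\Psi(Wn+r)-1)$ vanish at $n=0$, and their degrees do not depend on $w$. Put
$$c_w(n)=\mu\Big(A\cap\bigcap_j\Big(\prod_iT_i^{-[[P_{i,j}(n)]]}\Big)A\Big).$$

We use the uniform polynomial Szemer\'edi theorem (\cite{BL,BHMP}; see \cite[\S3]{K}). It provides $c>0$ and $N_0$, depending only on the measure of a set and on the number and degrees of integer polynomials vanishing at $0$, such that in any system the corresponding intersection has measure at least $c$ at some time $1\le k\le N_0$.

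For $v\in\Z^2$, apply it to the set $A\times[0,\frac12)^{\ell m}$ and the maps $\prod_iS_{i,j}^{P_{i,j}(kv)}$, expanded in powers of $k$. If $u$ and $\{t+u\}$ both lie in $[0,\frac12)$, then $[t+u]=[[t]]$. So for every $v$ there is $k\le N_0$ with $c_w(kv)\ge c$, where $c$ and $N_0$ do not depend on $v$ or $w$.

Let $v$ range over $[1,B^2/(4WN_0)]\times[1,B/(2WN_0)]$. Then $kv\in\Omega_{w,r}$, and each point arises from at most $N_0$ values of $v$. Thus
$$\liminf_{B\to\infty}\E_{n\in\Omega_{w,r}}c_w(n)\gg cN_0^{-3},$$
uniformly in $w$. Apply Proposition~\ref{P:comp} with $Q_{i,j}=q_{i,j}(\Psi-1)+\frac12$ and $f_j=\one_A$, and integrate over $A$. For a sufficiently large fixed $w$,
$$\liminf_{B\to\infty}\E_{n\in\Omega_{w,r}}\Lambda_{w,r}(n)c_w(n)>0.$$
The other classes in \eqref{E:avg} contribute non-negative amounts. This proves Theorem~\ref{T:rec}, and with it Theorem~\ref{T:comb}.
\end{proof}

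\end{document}
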